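# On bubblings of branched projective structures with the same holonomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that two branched complex projective structures with the same holonomy, on a closed surface of genus $g\geq2$, become isomorphic after finitely many bubblings. The holonomy is arbitrary. This answers a question of Gallo, Kapovich and Marden. We also show that, if the holonomy fixes no point of $\mathbb{CP}^1$, the space of marked structures with that holonomy and $d$ branch points is connected for $d\geq 3g-2$. The two results are linked by the decorated monodromy of Mondello and Panov. For surfaces with conical points of non-integral angles, the monodromy decorated at those points is a complete invariant up to bubbling.

## 1 Introduction

A branched projective structure on a closed oriented surface $S$ is an atlas whose charts are finite branched covers of open subsets of $\mathbb{CP}^1$ and whose transition maps are Möbius transformations. Spherical metrics whose conical angles are multiples of $2\pi$ are examples. Every such structure has a holonomy $\rho:\pi_1(S)\to \mathrm{PSL}_2(\mathbb C)$, and Gallo, Kapovich and Marden [GKM] proved that every non-elementary $\rho$ occurs.

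The holonomy does not determine the structure, because it is preserved by two classical surgeries. *Grafting* inserts an annulus along a suitable closed curve, and *bubbling* inserts a slit sphere along a suitable arc. Problem 12.1.2 of [GKM] asks whether these surgeries and their inverses connect any two branched structures with the same holonomy. We prove that they do, and that bubblings are enough.

We start from an idea of Mondello and Panov [MP]. A loop around a branch point has trivial holonomy, so $\rho$ does not record where that point is. For spherical surfaces they restore this information by *decorating* $\rho$ with the developed positions of the conical points.

Our proof has three steps. First, one value of the decoration can be changed by a bubbling followed by a debubbling. Second, the values of the decoration are local coordinates on the space of structures with holonomy $\rho$ and simple branch points. Third, this space is connected when there are enough branch points. The last step follows the pattern of [MP]: a first-order computation gives smoothness, and a proper map with connected fibers gives connectedness.

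The surgeries are studied in Section 2 and the spaces of structures in Section 3. Conical points of non-integral angles are treated in Section 4.

### 1.1 Setting

**Surface.** Except in Theorem $\widehat{\mathrm I}$ and Section 4, $S$ is a closed, connected, oriented surface of genus $g\geq2$. We write $\pi=\pi_1(S)$, and $\mathcal T$ denotes the Teichmüller space of $S$. We fix a homomorphism $\rho:\pi\to\mathrm{PSL}_2(\mathbb C)$.

**Structures.** A *structure* with holonomy $\rho$ is a pair $\sigma=(X,f)$, where $X\in\mathcal T$ and $f:\widetilde X\to\mathbb{CP}^1$ is a non-constant, $\rho$-equivariant holomorphic map, called the developing map. Thus structures are marked. We do not divide by the centralizer of $\rho$; Theorem I and the connectedness statements below pass to that quotient.

If $m_x$ is the local degree of $f$ over $x\in X$, the *order* of $\sigma$ is $\sum_x(m_x-1)$. The structure is *simple* if $m_x\leq 2$ for all $x$. Let $\mathcal M_d(\rho)$ be the space of structures of order $d$, and $\mathcal M^s_d(\rho)$ its simple locus. A sequence of structures converges if the Riemann surfaces converge in $\mathcal T$ and the developing maps converge locally uniformly.

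**Decoration.** Let $\sigma$ be simple, and choose lifts $\tilde x_1,\dots,\tilde x_d$ of its branch points. Its *decoration* is
$$\big(f(\tilde x_1),\dots,f(\tilde x_d)\big)\in(\mathbb{CP}^1)^d .$$
For nearby structures the lifts are chosen by continuity. For spherical surfaces this is the normalized decoration of [MP].

**Bubbling.** A *bubbling arc* is an embedded compact arc $a\subset X$, with no branch point in its interior, whose lifts are mapped injectively by $f$ onto smooth arcs. Cut $X$ along $a$, cut $\mathbb{CP}^1$ along a developed image of $a$, and glue the two surfaces crosswise. The inserted slit sphere is a disk, and collapsing it onto $a$ gives the new surface a marking.

The resulting structure $\mathrm{Bub}(\sigma,a)$ has holonomy $\rho$, and the local degree at each endpoint of $a$ has increased by one. The inverse operation is a *debubbling*. A bubbling is *regular* if the endpoints of $a$ are not branch points of $\sigma$. We write $\sigma\leq\tau$ if $\tau$ is obtained from $\sigma$ by finitely many bubblings.

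### 1.2 Main results

Our first result answers the question of [GKM].

**Theorem I (Stable equivalence).** *Let $\sigma,\sigma'$ be structures of orders $d,d'$ with the same holonomy $\rho$.*

*(i) There is a structure $\tau$ with $\sigma\leq\tau$ and $\sigma'\leq\tau$.*

*(ii) In particular, $\sigma$ and $\sigma'$ are joined by a finite sequence of bubblings and debubblings. If both are simple, these can all be chosen regular.*

*(iii) If $\rho$ fixes no point of $\mathbb{CP}^1$, the sequence in (ii) can be chosen among structures of order at most $\max(d,d',3g-1)+2$.*

Regular bubblings and debubblings never affect a branch point of local degree at least $3$. So some hypothesis on the branching is needed in the second claim of (ii).

The earlier answers known to us restrict both the holonomy and the branching. Unbranched structures are related by graftings and their inverses when $\rho$ is quasi-Fuchsian, by Goldman [Go1], and when $\rho$ is Schottky or purely loxodromic, by Baba [Ba1, Ba2]. For quasi-Fuchsian $\rho$, Calsamiglia, Deroin and Francaviglia [CDF1] relate all branched structures if continuous movements of branch points are also allowed. They also realize a simple grafting by a bubbling and a debubbling. Ruffoni [Ru] dispenses with the movements for generic structures with quasi-Fuchsian holonomy and two branch points. We do not address the companion question in [GKM], whether graftings alone suffice for unbranched structures.

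The second result concerns the spaces $\mathcal M_d(\rho)$. Call $d$ *admissible* if $d$ is even and $\rho$ lifts to $\mathrm{SL}_2(\mathbb C)$, or if $d$ is odd and $\rho$ does not lift.

**Theorem II (Spaces of structures with fixed holonomy).**

*(o) The space $\mathcal M_d(\rho)$ is empty unless $d$ is admissible. It is a complex manifold of dimension $d$, and the decoration gives local holomorphic coordinates on $\mathcal M^s_d(\rho)$.*

*(i) If $\rho$ fixes no point of $\mathbb{CP}^1$ and $d\geq3g-2$ is admissible, then $\mathcal M_d(\rho)$ is non-empty and connected.*

*(ii) For every $\rho$ and every $d\geq 8g-7$, the space $\mathcal M_d(\rho)$ is connected or empty.*

*In cases (i) and (ii), the simple locus is dense and connected.*

Most of part (o) is known. See [GKM] for the parity, and the appendix of [CDF1] for an atlas when $\rho$ is non-elementary. Non-emptiness is covered by Le Fils [LF].

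The new content is connectedness. For quasi-Fuchsian $\rho$ it holds for all $d>0$ by [CDF1]. For general $\rho$, a lower bound linear in $g$ is unavoidable: Example 3.4 gives a $\rho$ without fixed points for which $\mathcal M_{2g-1}(\rho)$ is disconnected. In particular, the bound in (i) is sharp in genus $2$. We do not know the optimal bound in higher genus.

Now consider the moduli space of spherical surfaces of genus $g$ with $d$ unordered conical points of angle $4\pi$, whose monodromy fixes no point of the sphere. It is foliated by the deformations that preserve the monodromy.

**Corollary III (Isomonodromic leaves).** *Let $d\geq3g-2$. Two such surfaces lie on the same leaf if and only if their monodromies agree up to conjugation and the action of the mapping class group. The foliation is ergodic: given two disjoint Borel unions of leaves, the monodromies of one of them form a set of measure zero.*

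This way of deducing dynamics from connectedness is the transfer principle used in [CDF2] for abelian differentials.

Finally, we allow conical points $y_1,\dots,y_n$ of angles $2\pi\vartheta_i$, with $\vartheta_i>0$ not an integer. Here $S$ may have any genus, provided $\dot S=S\setminus\{y_1,\dots,y_n\}$ has negative Euler characteristic. The holonomy and the marking refer to $\dot S$. Near $y_i$, each branch of $f$ must be $z^{\vartheta_i}$ in a suitable local coordinate and a suitable Möbius coordinate on $\mathbb{CP}^1$.

The limits of these branches at $y_i$ are fixed points of the corresponding peripheral holonomies. They form the *decoration at $y_i$*. A bubbling arc may now have one endpoint at a conical point.

**Theorem $\widehat{\mathrm I}$ (Stable equivalence with conical points).** *Let $\sigma,\sigma'$ be two such structures with the same holonomy. There is a structure $\tau$ with $\sigma\leq\tau$ and $\sigma'\leq\tau$ if and only if $\sigma$ and $\sigma'$ have the same decoration at $y_1,\dots,y_n$.*

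When the holonomy takes values in $\mathrm{SO}_3(\mathbb R)$, this classifies marked spherical surfaces up to bubbling.

## 2 Conventions and surgeries

The arguments in this section are topological. When we modify a developing map as a branched cover, the new complex structure is the one pulled back from $\mathbb{CP}^1$.

### 2.1 Conventions

**Arc systems.** An *arc system* is a finite set $A$ of bubbling arcs, any two of which meet at most in common endpoints. Inserting all the slit spheres at once gives a structure $\mathrm{Bub}(\sigma,A)$. If $A=A_1\sqcup A_2$, then $A_2$ is an arc system in $\mathrm{Bub}(\sigma,A_1)$ and
$$\mathrm{Bub}(\sigma,A)=\mathrm{Bub}(\mathrm{Bub}(\sigma,A_1),A_2).$$

**Lenses.** Every bubbling arc $a$ can be thickened to a *lens* $\Lambda$. This is a closed disk bounded by two bubbling arcs with the same endpoints as $a$. It develops injectively, its interior contains the interior of $a$, and it contains no branch point except possibly the two endpoints.

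The following invariance is known (see [CDF1]).

**Lemma 2.1 (Perturbing an arc).** *All bubbling arcs that join the two corners of a lens through its interior give the same bubbling.*

*Proof.* Let $a$ be such an arc and $a'$ a side of the lens. They bound a disk $\Lambda'$. Both $\mathrm{Bub}(\sigma,a)$ and $\mathrm{Bub}(\sigma,a')$ are assembled from $X\setminus\Lambda'$, from $\mathbb{CP}^1\setminus f(\Lambda')$, and from two copies of $\Lambda'$. In both, one copy joins the side $a$ of the first piece to the side $a'$ of the second, and the other copy joins the two remaining sides. So the two structures are isomorphic by a map that is the identity on $X\setminus\Lambda'$. ∎

**Covers of a disk.** Let $D\subset\mathbb{CP}^1$ be a smooth closed disk with three distinct interior points $p_1,p_2,p_3$. A *picture* is an orientation-preserving diffeomorphism from $D$ to a round disk that places $p_1,p_2,p_3$ from left to right on the horizontal diameter. We take the lowest point $o$ of the disk as base point. Let $\gamma_k$ be the loop that runs straight from $o$ towards $p_k$, circles it clockwise and returns.

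A branched cover of $D$, branched only over the $p_k$ and with labelled fiber over $o$, is determined by the triple $(t_1,t_2,t_3)$ of monodromies of the $\gamma_k$. We compose permutations from left to right, so the boundary monodromy is $t_1t_2t_3$. The *sheet* $i$ is the lift of the closed lower half-disk through the point labelled $i$. We use two operations.

**(B)** Bubbling along the lift of the segment $[p_1,p_2]$ to the sheet $i$ adds a sheet $*$ and changes the triple to
$$\big(t_1(i\,*),\ (i\,*)t_2,\ t_3\big).$$
The new boundary circle is capped by $\mathbb{CP}^1\setminus D$. The same rule applies to $[p_2,p_3]$ and the last two entries.

**(T)** Changing the picture by a Dehn twist about a curve that encloses $[p_k,p_{k+1}]$ conjugates $t_k$ and $t_{k+1}$ by $(t_kt_{k+1})^{\pm1}$, and leaves the other entry unchanged. The cover itself and the labels over $o$ do not change.

Operation (T) is the square of a classical Hurwitz move.

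### 2.2 Changing one value of the decoration

Let $\Delta\subset X$ be a closed disk that develops onto $D$ as a cover of degree $m\geq2$, with a single branch point, lying over $p_1$. Its triple is $(c,1,1)$, where $c$ is an $m$-cycle. Write
$$c=c'\,(i\,j),$$
where $c'$ fixes $j$ and permutes the other $m-1$ labels cyclically. Such a factorization exists for every $j$: take for $i$ the image of $j$ under $c$.

The cover with triple $(c',1,(i\,j))$ is connected and has total branching $m-1$. So it is a disk, and it has the same boundary as $\Delta$. Let $\sigma'$ be the structure obtained from $\sigma$ by substituting this disk for $\Delta$.

**Lemma 2.2 (Exchange).** *The bubbling of $\sigma'$ along the lift of $[p_1,p_2]$ to the sheet $i$ is also a regular bubbling of $\sigma$.*

*Proof.* Let $w$ be a cycle on $k+1\geq3$ letters. A factorization $w=ut$ into a $k$-cycle $u$ and a transposition $t$ is determined by the letter $x$ fixed by $u$, because $t$ must exchange $x$ with its image under $w$. Hence conjugation by the powers of $w$ permutes these factorizations transitively.

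By (B), the bubbling of $\sigma'$ in the statement has triple
$$\big(c'(i\,*),\ (i\,*),\ (i\,j)\big).$$
We have $(i\,*)(i\,j)=(j\,*)(i\,*)$. By the first paragraph with $k=2$, operation (T) on the last two entries leads to
$$\big(c'(i\,*),\ (j\,*),\ (i\,*)\big).$$
Next, $c'(i\,*)\cdot(j\,*)=c'(i\,j)\cdot(i\,*)$ are two factorizations of an $(m+1)$-cycle into an $m$-cycle and a transposition. So operation (T) on the first two entries leads to
$$\big(c,\ (i\,*),\ (i\,*)\big).$$
By (B) in the final picture, this is the bubbling of $\Delta$ along a lift of $[p_2,p_3]$, an arc that contains no branch point. The boundary and the labels have not changed, so the identification extends by the identity outside $\Delta$ and respects the markings. ∎

We say that $\sigma$ and $\sigma'$ differ by an *exchange*. Thus an exchange is a bubbling followed by a debubbling, and it preserves the order.

**Corollary 2.3 (Splitting and moving branch points).**

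*(i) Every structure is joined to a simple one by finitely many exchanges.*

*(ii) Suppose that $\Delta$ is a double cover of $D$ branched over $p$. Replacing it by the double cover branched over another interior point $p'$ is an exchange in which both bubblings are regular.*

*Proof.* An exchange replaces a point of local degree $m$ by two points of local degrees $m-1$ and $2$. Repeating it gives (i).

For (ii), take $m=2$, $p_1=p$, $p_3=p'$ and any third point $p_2$. Then $c'=1$, so the arc in $\sigma'$ contains no branch point either. The two ways of attaching a double cover along $\partial\Delta$ give the same structure, since they differ by its deck transformation. ∎

### 2.3 Common bubblings

We now show that a sequence of bubblings and debubblings can be replaced by one in which all the bubblings come first.

**Lemma 2.4 (Opening a gap).** *Let $a$ be a bubbling arc, divided into three consecutive subarcs $a_1,a_0,a_2$, and let $x$ be the endpoint of $a$ that lies in $a_2$. Suppose that $x$ is not a branch point, or that $a_0\cup a_2$ is short enough. Then $\mathrm{Bub}(\sigma,\{a_1,a_2\})$ is a bubbling of $\mathrm{Bub}(\sigma,a)$.*

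*Proof.* Under either hypothesis, $a_0\cup a_2$ has a closed disk neighbourhood that develops as a cover of a disk $D$, branched at most at $x$. If $x$ is not a branch point, take a thin neighbourhood on which $f$ is injective. Otherwise take a small disk around $x$.

We can arrange that $a$ meets this neighbourhood in a single subarc, and that $f(a)\cap D$ is the image of that subarc. Choose a picture in which this image is the horizontal segment from $p_1=f(x)$ to the right-hand boundary, with
$$f(a_2)=[p_1,p_2],\qquad f(a_0)=[p_2,p_3].$$
Let $c'$ be the monodromy at $p_1$, let $i$ be the sheet containing the subarc, and label by $j$ the sheet added by bubbling along $a$.

Over $D$, the structure $\mathrm{Bub}(\sigma,a)$ has triple $(c'(i\,j),1,1)$, and $\mathrm{Bub}(\sigma,a_1)$ has triple $(c',1,(i\,j))$. The two structures coincide outside these disks. The arc $a_2$ is the lift of $[p_1,p_2]$ to the sheet $i$, so Lemma 2.2 applies. ∎

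**Lemma 2.5 (Carrying an arc system across a bubbling).** *Let $A$ be an arc system and $b$ a bubbling arc in $\sigma$. There is an arc system $A'$ in $\mathrm{Bub}(\sigma,b)$ such that*
$$\mathrm{Bub}(\sigma,A)\leq \mathrm{Bub}(\mathrm{Bub}(\sigma,b),A').$$

*Proof.* By Lemma 2.1 we may put $b$ in general position. Its interior then avoids the endpoints of the arcs of $A$ and is transverse to these arcs, and at its endpoints $b$ is not tangent to them. So $b$ meets them in finitely many points.

Let $a\in A$ be an arc whose interior meets $b$, and regard it as an arc in $\mathrm{Bub}(\sigma,A\setminus\{a\})$. Use Lemma 2.4 to open a short gap near one end of $a$, beyond all the points where $b$ meets the interior of $a$. Bubble along the short remaining piece. The long remaining piece now has an endpoint that is not a branch point. So Lemma 2.4 allows us to open in it a second gap, whose interior contains all those intersection points.

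Doing this for every such $a$, we obtain an arc system $A'$ in $\sigma$ with $\mathrm{Bub}(\sigma,A)\leq\mathrm{Bub}(\sigma,A')$, and such that $A'\cup\{b\}$ is an arc system. Finally,
$$\mathrm{Bub}(\sigma,A')\leq\mathrm{Bub}(\sigma,A'\cup\{b\})=\mathrm{Bub}(\mathrm{Bub}(\sigma,b),A').\qquad∎$$

Write $\sigma\approx\sigma'$ if $\sigma$ and $\sigma'$ have a common upper bound for $\leq$. The next proof is the usual passage from strong confluence to confluence in rewriting theory [Hu].

**Proposition 2.6 (Transitivity).** *The relation $\approx$ is an equivalence relation.*

*Proof.* Suppose $\sigma\leq\tau$, and let $a$ be a bubbling arc in $\sigma$. Apply Lemma 2.5 once for each bubbling that leads from $\sigma$ to $\tau$. This gives an arc system $A'$ in $\tau$ with $\mathrm{Bub}(\sigma,a)\leq\mathrm{Bub}(\tau,A')$. So every bubbling of $\sigma$ lies below some $\tau_1\geq\tau$.

By induction, every $\tau'\geq\sigma$ has a common upper bound with $\tau$. If now $\sigma_1,\sigma\leq\tau$ and $\sigma,\sigma_2\leq\tau'$, such a bound lies above both $\sigma_1$ and $\sigma_2$. ∎

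## 3 Spaces of structures with fixed holonomy

As in [GKM], we view developing maps as sections of a flat $\mathbb{CP}^1$-bundle. We then enlarge $\mathcal M_d(\rho)$ to a space that is proper over $\mathcal T$.

### 3.1 Topology and analytic structure

**The bundle $\mathcal E$.** Let $\mathcal C\to\mathcal T$ be the universal curve. Since $\mathcal T$ is contractible, $\mathcal C$ is homotopy equivalent to $S$, and $\rho$ defines a flat holomorphic $\mathbb{CP}^1$-bundle on $\mathcal C$.

We have $H^3(\mathcal C,\mathbb Z)=0$. We also have $H^2(\mathcal C,\mathcal O)=0$, because $\mathcal T$ is Stein and the fibers are compact curves. Hence $H^2(\mathcal C,\mathcal O^*)=0$, and the flat bundle is the bundle of lines in a holomorphic vector bundle $\mathcal E$ of rank $2$. The transition matrices of $\mathcal E$ can be taken to be constant matrices multiplied by scalar functions.

Let $E$ be the restriction of $\mathcal E$ to a fiber $X$, and let $K$ be the canonical bundle of $X$. The degree of $E$ does not depend on $X$. Its parity is the Stiefel–Whitney class of the sphere bundle, which is the obstruction to lifting $\rho$ to $\mathrm{SL}_2(\mathbb C)$.

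**Line subbundles.** Equivariant holomorphic maps $f:\widetilde X\to\mathbb{CP}^1$ correspond to line subbundles $L\subset E$. The bundle $f^*T\mathbb{CP}^1$ descends to $\mathrm{Hom}(L,E/L)$, which has degree
$$e(L)=\deg E-2\deg L .$$
If $f$ is non-constant, counting the zeros of $df$ shows that its order is $2g-2+e(L)$. In particular, the order is admissible. If $f$ is constant, then $\mathrm{Hom}(L,E/L)$ is flat and $e(L)=0$. In both cases
$$e(L)\geq 2-2g. \tag{1}$$

**The space $\mathcal Q_d$.** Let $d$ be admissible, and define $\ell$ by
$$d=2g-2+\deg E-2\ell .$$
Let $\mathcal Q_d$ be the relative Quot space of triples $(X,L,[s])$, where $X\in\mathcal T$, $L\in\mathrm{Pic}^\ell(X)$, and $s:L\to E$ is a non-zero homomorphism up to scale. The map $s$ may have zeros. Its image generates a line subbundle, and so defines an equivariant map $f_s$.

**Lemma 3.1 (Equations for $\mathcal Q_d$).** *The map $\mathcal Q_d\to\mathcal T$ is proper. Locally, $\mathcal Q_d$ is cut out by $r$ holomorphic equations in a manifold of dimension $d+r$, for some $r$. The space $\mathcal M_d(\rho)$ is the open subset where $s$ has no zeros and $f_s$ is non-constant.*

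*Proof.* Work over a small ball in $\mathcal T$. Let $\mathcal J$ be the relative Picard variety of degree $\ell$, which has dimension $4g-3$, and let $\mathcal L$ be a Poincaré bundle. Let $Z$ be a sum of disjoint sections of $\mathcal C$, so numerous that $H^1(X,L^{-1}\otimes E(Z))=0$ for all $(X,L)\in\mathcal J$. Restriction to $Z$ is a morphism $u:F\to G$ of vector bundles on $\mathcal J$, with fibers
$$H^0\big(X,L^{-1}\otimes E(Z)\big)\longrightarrow H^0\big(Z,L^{-1}\otimes E(Z)|_Z\big).$$
Its kernel is $\mathrm{Hom}(L,E)$, also after any base change, and its cokernel is $H^1(X,L^{-1}\otimes E)$. By Riemann–Roch,
$$\operatorname{rk}F-\operatorname{rk}G=d-4g+4. \tag{2}$$
Over our ball, $\mathcal Q_d$ is the zero scheme of $\mathcal O(-1)\to G$ in the bundle of lines $\mathbb P(F)$. It is therefore proper over the ball, and
$$\dim\mathbb P(F)-\operatorname{rk}G=(4g-3)+(d-4g+4)-1=d .$$

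The last claim is clear at the level of sets, and convergence in this open subset implies convergence of developing maps. Conversely, suppose that $(X_k,f_k)\to(X,f)$ in $\mathcal M_d(\rho)$. Every limit point $(X,L,[s])$ in $\mathcal Q_d$ satisfies $f_s=f$, and comparing degrees shows that $s$ has no zeros. By properness, the sequence converges to $(X,f)$ in $\mathcal Q_d$. ∎

### 3.2 First-order computations

Fix $(X,L,[s])\in\mathcal Q_d$ and put $V=L^{-1}\otimes E$. On a suitable cover of $X$ by coordinate disks $U_i$, the section $s$ of $V$ is given by holomorphic maps $s_i:U_i\to\mathbb C^2$ with
$$s_i=g_{ij}A_{ij}s_j,$$
where the $g_{ij}$ are scalar functions and the $A_{ij}$ are constant matrices.

Differentiating this relation shows that $s_i$ and its derivative $s_i'$ generate a well-defined subsheaf $W\subset V$. It also shows that the *Wronskian* $\det(s_i,s_i')$ is a section of $K\otimes\det V$, a line bundle of degree $d$. The Wronskian vanishes identically exactly when $f_s$ is constant.

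The following computation is a variant of the obstruction calculus for subbundles under isomonodromic deformation (see [BHH]). It is important that it holds also when $s$ has zeros.

**Proposition 3.2 (Tangent spaces).** *If $f_s$ is non-constant, then $\mathcal Q_d$ is smooth of dimension $d$ at $(X,L,[s])$. At a point of $\mathcal M_d^s(\rho)$, the differential of the decoration is an isomorphism.*

*Proof.* Since the Wronskian is non-zero, $W$ is locally free with basis $s_i,s_i'$, and $V/W$ is a torsion sheaf of length $d$. We construct an injection from the Zariski tangent space into $H^0(V/W)$.

A tangent vector gives a deformation of $(X,L,s)$ over $\mathbb C[\varepsilon]/(\varepsilon^2)$. The disks are reglued by vector fields $\xi_{ij}\partial_{z_i}$, which represent its Kodaira–Spencer class. The scalars $g_{ij}$ are deformed, and $s_i$ becomes $s_i+\varepsilon\dot s_i$. The matrices $A_{ij}$ do not change, because the $\mathbb{CP}^1$-bundle is flat on all of $\mathcal C$. Regarding the $\dot s_i$ as local sections of $V$, the gluing condition reads
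$$\dot s_i-\dot s_j=\xi_{ij}\,s_i'+h_{ij}\,s_i \tag{3}$$
for some functions $h_{ij}$. So the $\dot s_i$ define a section of $V/W$. Changing the local trivializations of the deformation changes $\dot s_i$ by an arbitrary section of $W$ over $U_i$. We thus obtain a well-defined linear map to $H^0(V/W)$.

Suppose that a tangent vector is sent to zero. After changing trivializations, all the $\dot s_i$ vanish. Since $s_i$ and $s_i'$ are independent, (3) gives $\xi_{ij}=0$ and $h_{ij}=0$. So the Kodaira–Spencer class vanishes, and the vector is tangent to the fiber over $X$. As $X$ has no non-zero holomorphic vector field, the trivializations of the disks are those of the constant family. The deformations of $L$ and of $[s]$ are then trivial too. This proves injectivity.

The tangent space therefore has dimension at most $d$. By Lemma 3.1 and the implicit function theorem, $\mathcal Q_d$ is smooth of dimension $d$ at our point, and the map to $H^0(V/W)$ is an isomorphism.

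At a simple branch point $x$ of a structure, normalize $s_i=(f,1)$ and $\dot s_i=(\dot f,0)$. The stalk of $V/W$ is $\mathcal O_x/(f')=\mathbb C$, and the class of $\dot s_i$ is $\dot f(x)$. Since $f'(x)=0$, this is the first variation of the critical value. So on $\mathcal M^s_d(\rho)$ our isomorphism is the differential of the decoration. ∎

### 3.3 Density and connectedness

We use two results of Fulton and Lazarsfeld [FL] (see also [ACGH, Chapter VII]).

**(a)** Let $u:F\to G$ be a morphism of vector bundles on an irreducible projective variety $Y$, with $F^\vee\otimes G$ ample, and let $k\leq\min(\operatorname{rk}F,\operatorname{rk}G)$. If
$$\dim Y>(\operatorname{rk}F-k)(\operatorname{rk}G-k),$$
then the locus where $u$ has rank at most $k$ is non-empty and connected.

**(b)** Let $\mathcal N$ be a Poincaré bundle on $X\times\mathrm{Pic}^m(X)$, with $m\geq 2g-1$, trivial on $\{x_0\}\times\mathrm{Pic}^m(X)$. Then the dual of its direct image on $\mathrm{Pic}^m(X)$ is ample.

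Degeneracy loci were applied to line subsheaves of a fixed vector bundle by Ghione [Gh]. We include the argument in the form we need.

**Proposition 3.3 (Connectedness of the fibers).** *If $d\geq 3g-2$ is admissible, every fiber of $\mathcal Q_d\to\mathcal T$ is non-empty and connected.*

*Proof.* Fix $X$. The fiber over $X$ maps onto
$$N=\{L\in\mathrm{Pic}^\ell(X)\ :\ \mathrm{Hom}(L,E)\neq0\},$$
and the fibers of this map are projective spaces. So it suffices to show that $N$ is non-empty and connected. If $d\geq4g-3$, then $N=\mathrm{Pic}^\ell(X)$ by (2). Assume now that $d\leq 4g-4$.

Consider $u:F\to G$ over $\mathrm{Pic}^\ell(X)$, with $\mathcal L$ trivial on $\{x_0\}\times\mathrm{Pic}^\ell(X)$. The bundle $E$ is an extension of two line bundles. So, for $Z$ large, $F$ is an extension of two direct images as in (b), and $F^\vee$ is ample. The bundle $G$ is a direct sum of line bundles $\mathcal L^{-1}|_{\{x\}\times\mathrm{Pic}^\ell(X)}$, which are algebraically trivial. Hence $F^\vee\otimes G$ is ample.

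The set $N$ is the locus where $u$ has rank at most $\operatorname{rk}F-1$. By (2), the condition in (a) becomes $g>4g-3-d$, which is our hypothesis. ∎

*Proof of Theorem II.* (o) The parity was determined in Section 3.1. The remaining claims follow from Lemma 3.1 and Proposition 3.2.

(i) Since $\rho$ has no fixed point, no $f_s$ is constant. So the whole of $\mathcal Q_d$ is a manifold, by Proposition 3.2. It maps properly onto the connected space $\mathcal T$ with connected fibers, by Proposition 3.3. Hence it is connected.

The complement of $\mathcal M_d(\rho)$ is the locus where $s$ has a zero. This is a closed analytic subset, by the proper mapping theorem. A triple with exactly $b\geq1$ zeros, counted with multiplicity, is determined by a structure of order $d-2b$ and an effective divisor of degree $b$. By (o), such data form a manifold of dimension $d-b$. So this analytic subset is proper, and $\mathcal M_d(\rho)$ is non-empty and connected.

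(ii) We may assume that $d$ is admissible. Suppose that $H^1(X,L^{-1}\otimes E)\neq0$ for some $X$ and some $L$ of degree $\ell$. Serre duality gives a non-zero map $E\to L\otimes K$. Its kernel is a line subbundle $L'$ with $\deg(E/L')\leq \ell+2g-2$, so
$$e(L')=2\deg(E/L')-\deg E\leq 6g-6-d .$$
By (1), this forces $d\leq 8g-8$.

Thus, for $d\geq8g-7$, the morphism $u$ is everywhere surjective. Then $\mathcal Q_d$ is a bundle of projective spaces over the relative Picard variety, and so it is a connected manifold. A constant $f_s$ forces $s$ to have zeros, because $\deg E-2\ell\neq0$. Hence $\mathcal M_d(\rho)$ is again the complement of a closed analytic subset.

Finally, the non-simple locus in $\mathcal M_d(\rho)$ is the closed analytic subset where the Wronskian has a multiple zero. If $\mathcal M_d(\rho)$ is non-empty, this subset is proper by Corollary 2.3(i). So in cases (i) and (ii) the simple locus is dense and connected. ∎

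**Example 3.4 (A disconnected space of order $2g-1$).** Let $H\subset\mathrm{SO}_3(\mathbb R)$ be the Klein four-group, and let $q:\mathbb{CP}^1\to\mathbb{CP}^1/H\cong\mathbb{CP}^1$ be the quotient map, branched over $0,1,\infty$. Let $h:X\to\mathbb{CP}^1$ be a hyperelliptic map with Weierstrass points $w_0,w_1,w_\infty$ over these three values.

The map $h$ lifts through $q$ to a developing map, branched at the other $2g-1$ Weierstrass points. Its holonomy $\rho:\pi\to H$ pulls back the three non-trivial characters of $H$ to the three classes $w_i-w_j$ of order two. So $\rho$ is onto, and it has no fixed point.

By Gauss–Bonnet, every $(X',f)\in\mathcal M_{2g-1}(\rho)$ has spherical area $2\pi$. The quotient $\mathbb{CP}^1/H$ has area $\pi$, so $q\circ f$ has degree $2$ on $X'$. Hence all these structures arise by the same construction. On a given marked surface, $\rho$ determines the three Weierstrass points, hence it determines $h$, and $h$ has four lifts.

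Thus $\mathcal M_{2g-1}(\rho)$ is a four-sheeted covering of a union of components of the hyperelliptic locus in $\mathcal T$. These components are contractible, so $\mathcal M_{2g-1}(\rho)$ is disconnected.

### 3.4 Stable equivalence

**Lemma 3.5 (Nearby structures).** *Every $\sigma\in\mathcal M^s_d(\rho)$ has a neighbourhood whose points are joined to $\sigma$ by at most $d$ exchanges, with all bubblings regular.*

*Proof.* Let $p=(p^1,\dots,p^d)$ be the decoration of $\sigma=(X,f)$. Choose disjoint closed disks $\Delta_k$ around the branch points, developing as double covers of round disks $D_k$.

For $p'$ close to $p$, choose diffeomorphisms $\varphi_k$ of $D_k$ that are the identity near the boundary, send $p^k$ to $p'^k$, and tend smoothly to the identity as $p'\to p$. Replace $f$ by $\varphi_k\circ f$ on the chosen lift of $\Delta_k$, and extend equivariantly. This gives a structure $\sigma(p')$ with decoration $p'$. By Corollary 2.3(ii), it is joined to $\sigma$ by at most $d$ exchanges of the required kind.

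As $p'\to p$, the Beltrami coefficient of the new complex structure tends uniformly to zero, and the developing map tends to $f$. So $\sigma(p')\to\sigma$. By Theorem II(o), the decoration is injective near $\sigma$. Hence every structure close enough to $\sigma$ equals $\sigma(p')$, where $p'$ is its decoration. ∎

*Proof of Theorem I.* Both $d$ and $d'$ are admissible. Let $d_0=3g-2$ if $\rho$ has no fixed point, and $d_0=8g-7$ otherwise. Let $N$ be the least admissible integer with $N\geq\max(d,d',d_0)$.

Regular bubblings along small arcs turn $\sigma$ and $\sigma'$ into structures of order $N$. These are simple if $\sigma$ and $\sigma'$ are. Otherwise we make them simple by Corollary 2.3(i).

Consider the equivalence relation on $\mathcal M_N^s(\rho)$ generated by exchanges in which both bubblings are regular. Its classes are open by Lemma 3.5, and $\mathcal M^s_N(\rho)$ is connected by Theorem II. So there is only one class, which proves (ii).

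All the structures involved have order at most $N+2$. If $\rho$ has no fixed point, then $N\leq\max(d,d',3g-1)$, which proves (iii). Part (i) follows from (ii) and Proposition 2.6. ∎

*Proof of Corollary III.* After choosing a marking and a developing map, a surface as in the statement is a point of $\mathcal M_d^s(\rho)$, with $\rho$ valued in $\mathrm{SO}_3(\mathbb R)$. Its leaf is the image of its connected component. So the first claim follows from Theorem II(i).

Two disjoint Borel unions of leaves therefore have disjoint sets of monodromies. These sets are invariant under the mapping class group, and they are measurable as continuous images of Borel sets. They lie in the component of $\mathrm{Hom}(\pi,\mathrm{SO}_3(\mathbb R))/\mathrm{SO}_3(\mathbb R)$ determined by the parity of $d$. The mapping class group acts ergodically on this component for the symplectic measure [Go2, PX]. Hence one of the two sets has measure zero. ∎

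## 4 Conical points

We keep the notation of Theorem $\widehat{\mathrm I}$ and write $y=y_1+\dots+y_n$. The results of Section 2 apply unchanged to arcs and disks in $\dot S$. What remains is to adapt Section 3, and the decoration at the conical points tells us how to extend the flat bundle across them.

*Proof of Theorem $\widehat{\mathrm I}$.* A bubbling does not change the limit of any branch of $f$ at $y_i$. So the condition is necessary.

Conversely, assume that the decorations agree. At the fixed point selected by the decoration, the holonomy around $y_i$ has multiplier $\exp(2\pi\sqrt{-1}\,\vartheta_i)$. So the values of $\vartheta_i$ for $\sigma$ and $\sigma'$ differ by an integer. Bubbling along a short radial arc that ends at $y_i$ increases $\vartheta_i$ by one. We may thus assume that $\sigma$ and $\sigma'$ have the same angles. From now on, all structures have these angles and this decoration, and the order counts only the branch points in $\dot S$.

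*The bundle.* Let $\mathcal T$ be the Teichmüller space of $\dot S$. It is Stein and contractible, of dimension $3g-3+n$. Let $\mathcal C\to\mathcal T$ be the family of compact curves, with its sections $y_i$. The holonomy defines a flat $\mathbb{CP}^1$-bundle away from these sections.

Near $y_i$, take a local equation $z$ of the section. Take also a Möbius coordinate $w$ that is $0$ at the decoration and $\infty$ at the other fixed point of the peripheral holonomy. Then $v=w/z^{\vartheta_i}$ is a single-valued fiber coordinate, and we use it to extend the bundle across $y_i$. Other choices multiply $v$ by a nowhere vanishing holomorphic function.

As in Section 3.1, the extended bundle is the bundle of lines in some $\mathcal E$. Our structures are exactly its holomorphic sections over the fibers $X$ that satisfy $v(y_i)\neq0,\infty$ for all $i$.

*First-order computation.* Define $\mathcal Q_d$ as before, now with
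$$d=2g-2+n+\deg E-2\ell .$$
The count in Lemma 3.1 again gives $d$, because both $\dim\mathcal T$ and $d$ have increased by $n$.

Near $y_i$, write $s=(s^1,s^2)$ with $v=s^1/s^2$, and replace the derivative $s'$ by
$$\nabla s=\big(z\,\partial_zs^1+\vartheta_i s^1,\ z\,\partial_zs^2\big).$$
This is the derivative along $z\partial_z$ in the flat frame. The Wronskian is now a section of $K(y)\otimes\det V$, which has degree $d$. Its value at $y_i$ is $-\vartheta_is^1s^2$. So the simple structures of order $d$ are the points of $\mathcal Q_d$ whose Wronskian has only simple zeros, none of them at a point $y_i$. They form the complement of a closed analytic subset. Moreover, the orders of all our structures have the same parity.

In the proof of Proposition 3.2, choose the cover so that no $y_i$ lies in an overlap. Equation (3) is then unchanged. Near $y_i$, an infinitesimal change of coordinate $\eta\, z\partial_z$ changes $\dot s$ by $\eta\nabla s$, up to sign and a multiple of $s$. There is no non-zero holomorphic vector field on $X$ that vanishes on $y$. So the same proof applies, with $W$ generated by $s$ and $\nabla s$ near $y_i$. It shows that the developed positions of the $d$ branch points are local coordinates on the simple locus. Hence Lemma 3.5 holds.

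*Connectedness.* Let $L'\subset E$ be a line subbundle. If it is not flat over $\dot S$, its Wronskian is non-zero, and so $e(L')\geq2-2g-n$. If it is flat, then near each $y_i$ it is given by $w=0$ or $w=\infty$. In that case $\mathrm{Hom}(L',E/L')$ carries a logarithmic connection with residues $\pm\vartheta_i$, and so $e(L')\geq-\sum_i\vartheta_i$.

Thus $e(L')$ is bounded below independently of $X$. The Serre duality argument in the proof of Theorem II(ii) now shows that, for all large $d$ of the right parity, $\mathcal Q_d$ is a bundle of projective spaces over the relative Picard variety. Its simple locus is therefore connected.

As in the proof of Theorem I, it follows that $\sigma$ and $\sigma'$ are joined by bubblings and debubblings along arcs in $\dot S$. Proposition 2.6 then gives a common upper bound. ∎
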